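\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\HH{\mathbb H}\def\bP{\mathbf P}
\def\cD{\mathcal D}\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cT{\mathcal T}
\def\Db{\mathrm D^b}\def\D{\mathrm D}
\def\hn{\widehat\nu}\def\hm{\widehat m}\def\hZ{\widehat Z}\def\hh{\widehat h}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ima}{Im}\DeclareMathOperator{\supp}{supp}

\title{Stability at all volumes in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
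\begin{abstract}
Let $X$ be a smooth projective variety in characteristic $p$. We show that on the perfection of $X$ the central charge $-\int e^{-(b+ia)H}\ch$ underlies a stability structure for every $a>0$, in which the Harder--Narasimhan polygon is replaced by a measure. As $a\to0$, this measure converges to the asymptotic cohomology of Frobenius pullbacks. The measure and its limit also exist for singular $X$, and they extend the Brenner--Trivedi formula for Hilbert--Kunz multiplicities to every dimension.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Stability conditions in the sense of \cite{Bri07} are now known to exist on every projective scheme \cite{Li26,LLL}. The construction requires the volume to be large. Bayer, Macr\`i and Toda \cite{BMT14} conjectured more, namely that $-\int e^{-B-i\omega}\ch$ is the central charge of a stability condition for \emph{every} ample $\omega$. The inequality proposed to prove this on threefolds is false \cite{Sch17}, and its valid replacement has a correction term depending on the variety \cite{LLPZ}. We show that in characteristic $p$ neither a bound on the volume nor a correction is needed, if one inverts Frobenius and allows the Harder--Narasimhan (HN) phases to be distributed continuously.

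Let $k$ be algebraically closed of characteristic $p>0$. Let $\iota\colon X\hookrightarrow\bP=\bP^N_k$ be an integral subvariety of dimension $n\geq1$, with hyperplane class $H$. We write $F$ for the absolute Frobenius, $q=p^e$, and $z=b+ia$ for a point of the upper half-plane $\HH$. The perfect complexes on the perfection of $X$ form the category
\[
\cD=\varinjlim\bigl(\Perf(X)\xrightarrow{F^*}\Perf(X)\xrightarrow{F^*}\cdots\bigr).
\]
For $E\in\Perf(X)$ put
\[
\hZ_z(E)=-\int_X e^{-zH}\ch(E).
\]
Since $\hZ_{pz}(F^*E)=p^n\hZ_z(E)$, this extends to $\cD$: an object $E$ of the $e$-th copy of $\Perf(X)$ has charge $q^{-n}\hZ_{qz}(E)$. Phase measures and the distance $\|\cdot\|$ are defined in Definition \ref{def:pm} below.

\begin{Thm}\label{thm:main}
For every $z\in\HH$ there is a phase measure $\hn_z$ on $\cD$ with central charge $\hZ_z$ and the following properties. Here $\hm_z(E)$ is the total mass of $\hn_z(E)$.
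\begin{enumerate}[(a)]
\item (Support.) We have $\hm_z(E)>0$ for $E\neq0$, and $|H^j\ch^{bH}_{n-j}(E)|\leq Ca^{-j}\,\hm_z(E)$ for $0\le j\le n$, with $C$ independent of $E$ and $z$.
\item (Vanishing.) If $\hn_z(E)$ is supported in $(\theta,\infty)$ and $\hn_z(E')$ in $(-\infty,\theta)$, then every $f\colon E\to E'$ satisfies $\hn_z(\Cone f)=\hn_z(E')+\hn_z(E[1])$, as the zero map does.
\item (HN filtrations.) Assume that $X$ is smooth. For each $\epsilon>0$, every $E\in\cD$ has a finite filtration with factors $B_1,\dots,B_r$, and there are $\phi_1>\dots>\phi_r$, such that
\[
\supp\hn_z(B_j)\subset[\phi_j-\epsilon,\phi_j+\epsilon],\qquad
\Bigl\|\hn_z(E)-\sum_j|\hZ_z(B_j)|\,\delta_{\phi_j}\Bigr\|\leq\epsilon .
\]
\item (Deformation.) The measure $\hn_z(E)$ is continuous in $z$, and $\hm_{b+ia}(E)$ is non-decreasing in $a$.
\end{enumerate}
\end{Thm}

Since all volumes are available, we can let the volume tend to zero. For $E\in\Perf(X)$ and $t\in\R$, set
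\[
\hh^j(E,t)=\lim_{q\to\infty}q^{-n}\,h^j\bigl(X,F^{e*}E\otimes\cO(\lfloor tq\rfloor)\bigr).
\]

\begin{Thm}\label{thm:boundary}
These limits exist, and in the sense of weak convergence
\[
\lim_{a\to0}\hn_{-t+ia}(E)=\sum_j\hh^j(E,t)\,\delta_{1-j}.
\]
\end{Thm}

Thus the HN data determine the asymptotic cohomology in every degree. For a vector bundle on a smooth curve, this is the description of $\hh^j$ by the strong HN filtration of \cite{Lan04}. Brenner \cite{Bre06} and Trivedi \cite{Tri05} used that description to compute Hilbert--Kunz multiplicities of two-dimensional graded rings. We obtain a formula in all dimensions.

\begin{Cor}\label{cor:HK}
Let $R$ be a standard graded domain over $k$ of dimension $n+1\geq2$, and let $X=\operatorname{Proj}R$. Let $I$ be an $R_+$-primary ideal generated by forms of degrees $d_1,\dots,d_r$, with syzygy bundle $V=\ker(\bigoplus_l\cO_X(-d_l)\to\cO_X)$. Then
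\[
e_{\mathrm{HK}}(I)=\int_0^\infty\Bigl(\frac{H^n}{n!}\Bigl(t^n-\sum_l(t-d_l)_+^n\Bigr)+\lim_{a\to0}\hn_{-t+ia}(V)\bigl([\tfrac12,\tfrac32]\bigr)\Bigr)dt .
\]
\end{Cor}

Theorem \ref{thm:main} falls short of the conjecture of \cite{BMT14} in two ways. It concerns the perfection in characteristic $p$, and says nothing in characteristic zero. It also does not give a stability condition in Bridgeland's strict sense, because the filtration in (c) is only approximate. Moreover, we do not prove that $\hn_z$ is independent of the embedding that defines $H$, although its limit at $a=0$ clearly is.

\subsection*{Phase measures}
For a finite positive measure $\nu$ on $\R$ with compact support, put
\[
\ell_\nu(\theta)=\int_{(\theta,\theta+1]}\sin\pi(\phi-\theta)\,d\nu(\phi),\qquad
\|\nu-\nu'\|=\int_\R|\ell_\nu-\ell_{\nu'}|\,d\theta .
\]

\begin{Def}\label{def:pm}
A \emph{phase measure} on a triangulated category $\cT$ assigns such a measure $\nu(G)$ to each isomorphism class, with $\nu(0)=0$. Writing $\ell_G=\ell_{\nu(G)}$, we require:
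\begin{itemize}
\item $\nu(G[1])$ is the translate of $\nu(G)$ by $1$;
\item the \emph{central charge} $Z(G)=\int e^{i\pi\phi}\,d\nu(G)$ is additive on triangles;
\item $\ell_G\leq\ell_{G'}+\ell_{G''}$ for every triangle $G'\to G\to G''$.
\end{itemize}
The \emph{mass} $m(G)$ is the total mass of $\nu(G)$.
\end{Def}

A stability condition $(\cP,Z)$ defines the phase measure $\nu(G)=\sum_j|Z(S_j)|\,\delta_{\phi(S_j)}$, where the $S_j$ are the HN factors of $G$ (Lemma \ref{lem:basic}). We write $G_{>\theta}\to G\to G_{\leq\theta}$ for its truncation triangles, and $\mathcal H_\theta(G)$ for the cohomology object in the heart $\cP((\theta,\theta+1])$.

\smallskip
\noindent\textbf{Convention.} All functors are derived. The letter $C$ denotes a constant that may change from line to line.

\medskip
\noindent\textbf{Proof strategy}: We rely on the following earlier results and ideas.
\begin{itemize}
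\item \cite{Li26,LLL} Projective space carries stability conditions $\sigma_z$ for all $z\in\HH$, descended from a power of an elliptic curve. Theorem \ref{thm:input} lists the facts that we use.
\item \cite{BMS16,LLPZ} Isogenies and Frobenius rescale the volume. In \cite{LLPZ}, the canonical filtration of \cite{Sun08} is used to control Frobenius pullbacks of tilt-semistable objects. Proposition \ref{prop:push} and Lemma \ref{lem:smooth} are analogues for $\sigma_z$.
\item \cite{Mon83} Monsky's proof that Hilbert--Kunz multiplicities exist is the model for Proposition \ref{prop:limit}. The integrand in Corollary \ref{cor:HK} is Trivedi's density function \cite{Tri18}.
\item \cite{LR23} On abelian surfaces, Lahoz and Rojas recover the cohomological rank functions of \cite{JP20} from HN filtrations at zero volume. This is the closest precedent for Theorem \ref{thm:boundary}.
\item \cite{Ike21,HKKP} The triangle inequality for masses is due to Ikeda, and mass measures appear in the program of Haiden, Katzarkov, Kontsevich and Pandit.
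\end{itemize}
The argument has three steps.
\begin{enumerate}[Step 1.]
\item Section \ref{sec:P}: on $\bP$, the functor $F^*$ carries $\sigma_z$ exactly to $\sigma_{pz}$, and $F_*$ goes back with an error $O(1/a)$.
\item Section \ref{sec:limit}: the normalized HN measures of $\iota_*F^{e*}E$ with respect to $\sigma_{qz}$ converge. The limit is $\hn_z(E)$.
\item Section \ref{sec:boundary}: if the restriction of a complex to a hyperplane has small mass, then the same holds for its HN truncations. This forces the phases to concentrate at the integers, where they count cohomology.
\end{enumerate}

\section{Comparing phase measures}

We have $\int\ell_\nu\,d\theta=\frac2\pi\nu(\R)$, so the total masses of $\nu$ and $\nu'$ differ by at most $2\|\nu-\nu'\|$. The distribution $\ell_\nu''+\pi^2\ell_\nu$ is $\pi$ times the sum of $\nu$ and its translate by $-1$. Hence $\ell_\nu$ determines $\nu$. Consider measures of bounded mass supported in a fixed compact interval. They form a weakly compact set, on which weak convergence implies convergence of $\ell_\nu$, both pointwise and in $L^1$. So on this set $\|\cdot\|$ is a complete metric inducing the weak topology.

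\begin{Lem}\label{lem:basic}
The HN measure of a stability condition is a phase measure. For any phase measure and any triangle $G'\to G\to G''$, we have
\[
m(G)\leq m(G')+m(G''),\qquad \|\nu(G)-\nu(G')\|\leq2m(G'').
\]
If $\nu(G')$ and $\nu(G'')$ are supported in a closed interval, then so is $\nu(G)$.
\end{Lem}
\begin{proof}
The function $\lambda_\theta=\Ima(e^{-i\pi\theta}Z)$ is additive and non-negative on $\cP((\theta,\theta+1])$, and $\ell_G(\theta)=\lambda_\theta(\mathcal H_\theta G)$. The long exact cohomology sequence gives the first claim. The inequalities follow by integrating $-\ell_{G''[-1]}\leq\ell_G-\ell_{G'}\leq\ell_{G''}$. Finally, $\nu$ is supported in $[x,y]$ if and only if $\ell_\nu$ vanishes outside $(x-1,y)$.
\end{proof}

The next lemma says that an almost ordered filtration has almost no cancellation.

\begin{Lem}\label{lem:filt}
Let $\nu$ be a phase measure and $0\leq\epsilon\leq\frac14$. Let $0=G_0\to\dots\to G_r=G$ be a filtration with factors $B_j$. Suppose that $\phi_1>\dots>\phi_r$ and $c_j\geq0$ satisfy
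\[
\supp\nu(B_j)\subset[\phi_j-\epsilon,\phi_j+\epsilon],\qquad|Z(B_j)-c_je^{i\pi\phi_j}|\leq\epsilon c_j .
\]
Then $\nu_0=\sum_jc_j\delta_{\phi_j}$ satisfies $\|\nu(G)-\nu_0\|\leq5\epsilon\,\nu_0(\R)$.
\end{Lem}
\begin{proof}
Fix $\theta$. Let $G'$ be the step of the filtration built from the factors with $\phi_j>\theta+1$, and $G''$ the step built from those with $\phi_j>\theta$. Put $M=\Cone(G'\to G'')$ and $Q=\Cone(G''\to G)$. Then
\[
\ell_M(\theta)\leq\ell_{G''}(\theta)+\ell_{G'[1]}(\theta),\qquad
\ell_{G''}(\theta)\leq\ell_G(\theta)+\ell_{Q[-1]}(\theta).
\]
The last term in each inequality vanishes by the support condition. The measure $\nu(M)$ is supported in $[\theta-\epsilon,\theta+1+\epsilon]$, and on this interval $\sin\pi(\phi-\theta)\leq0$ outside $(\theta,\theta+1]$. Therefore
\[
\ell_G(\theta)\geq\ell_M(\theta)\geq\Ima\bigl(e^{-i\pi\theta}Z(M)\bigr)\geq\ell_{\nu_0}(\theta)-\epsilon\,\nu_0((\theta,\theta+1]).
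\]
Integrating gives $\int(\ell_{\nu_0}-\ell_G)_+\leq\epsilon\,\nu_0(\R)$.

In the other direction, $m(B_j)\leq|Z(B_j)|/\cos\pi\epsilon\leq(1+4\epsilon)c_j$. So $\int(\ell_G-\ell_{\nu_0})\leq\frac8\pi\epsilon\,\nu_0(\R)$. The claim follows from $|x|=x+2(-x)_+$.
\end{proof}

Applying the lemma to the image of an HN filtration, we get:

\begin{Cor}\label{cor:functor}
Let $\Phi$ be an exact functor between categories with stability conditions $(\cP,Z)$ and $(\cP',Z')$, and let $\epsilon\leq\frac14$. Suppose that every $S\in\cP(\phi)$, for every $\phi$, satisfies $\Phi S\in\cP'([\phi-\epsilon,\phi+\epsilon])$ and $|Z'(\Phi S)-Z(S)|\leq\epsilon|Z(S)|$. Then $\|\nu'(\Phi G)-\nu(G)\|\leq5\epsilon\,m(G)$ for all $G$.\qed
\end{Cor}

\section{Frobenius on projective space}\label{sec:P}

Let $A$ be the $N$-th power over $k$ of an elliptic curve defined over $\mathbb F_p$. Let $h\colon A\to\bP$ be the quotient by $(\Z/2\Z)^N\rtimes S_N$. Let $\Lambda$ be the lattice that records the intersection numbers of Chern characters with products of fibres of the $N$ projections.

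For a finite morphism $f$, the semistable objects of $f_\sharp\sigma$ are those $G$ for which $f^*G$ is $\sigma$-semistable, and the central charge is $Z\circ f^*$. The pair $f^\sharp\sigma$ is defined in the same way using $f_*$.

The following results are due to \cite{Pol07,Liu21,FLZ22,LMP25,Li26} over $\mathbb C$, and to \cite[Sections 3--7]{LLL} over an arbitrary field. The bound in (5) is from \cite{LLL}. We have rescaled the parameter so that it refers to $h^*H$.

\begin{Thm}\label{thm:input}\leavevmode
\begin{enumerate}[(1)]
\item A stability condition on $A$ with respect to $\Lambda$ is invariant under translations. It is determined by its central charge and the phase of the skyscraper sheaves.
\item There is a continuous family $\tau_z=(\cP_z,Z_z)$, $z\in\HH$, of such stability conditions, with $Z_z=-(\deg h)^{-1}\int_Ae^{-zh^*H}\ch$. Skyscraper sheaves are stable of phase $1$, and each $h^*\cO(s)$ is semistable. We have $\tau_z\otimes h^*\cO(1)=\tau_{z+1}$ and the Bayer property $\cP_z(\theta)\subset\cP_{z+1}(\leq\theta)$.
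\item Let $f$ be a finite surjective morphism of smooth projective varieties with $f^*f_*\cP(\theta)\subset\cP(\leq\theta)$ for all $\theta$. Then $f_\sharp\sigma$ is a stability condition. In addition, $\sigma_z=h_\sharp\tau_z$ is a stability condition on $\bP$.
\item There is $a_X$ such that $\iota^\sharp\sigma_z$ is a stability condition on $\Db(X)$ whenever $a\geq a_X$.
\item There is $C$ such that $h^0(\bP,G)\leq C\,m_{\sigma_i}(G)$ for all $G\in\Db(\bP)$.
\end{enumerate}
\end{Thm}

We use the symbols $\cP_z,Z_z,\nu_z,m_z$ on both $A$ and $\bP$. On $\bP$ we have $Z_z=-\int e^{-zH}\ch$, and
\[
\nu_z(G)=\nu_z(h^*G),\qquad\nu_z(G(-s))=\nu_{z+s}(G).
\]

\begin{Lem}\label{lem:exact}
On $A$ and on $\bP$ we have $\nu_{pz}(F^*G)=p^N\nu_z(G)$. On $A$ we also have $\nu_z(F_*G)=\nu_{pz}(G)$.
\end{Lem}
\begin{proof}
On $A$, the morphism $F$ is the composite of the $k$-linear Frobenius isogeny $u$ and an automorphism induced by an automorphism of $k$. The latter preserves every $\tau_z$ by Theorem \ref{thm:input}(1), so it is enough to treat $u$.

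Since $A\times_{u,A,u}A\cong A\times\ker u$ and $\ker u$ is infinitesimal, $u^*u_*G$ is an iterated extension of copies of $G$. By Theorem \ref{thm:input}(3), $u_\sharp\tau_{pz}$ is a stability condition. It has the support property for $\Lambda$, because $u^*$ acts on $\Lambda_{\mathbb Q}$ by an invertible diagonal map. Its central charge is $p^NZ_z$, and skyscraper sheaves have phase $1$. By uniqueness its slicing is $\cP_z$. In other words, $G\in\cP_z(\theta)$ if and only if $u^*G\in\cP_{pz}(\theta)$.

Applying this to $u_*G$ shows that $u_*\cP_{pz}(\theta)\subset\cP_z(\theta)$. Moreover $Z_z(u_*G)=Z_{pz}(G)$. This proves both formulas on $A$. The formula on $\bP$ follows from $h\circ F=F\circ h$.
\end{proof}

\begin{Lem}\label{lem:amp}
On $\bP$, for every $z$:
\begin{enumerate}[(a)]
\item $\cP_z((0,1])\subset\D^{[-N,0]}$ and $\D^{[j,l]}\subset\cP_z((-N-l,1-j])$, where $\D^{[j,l]}$ refers to the standard t-structure.
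\item $\cO(s)$ is semistable of phase $1+\frac N\pi\arg(s-z)$, where $\arg\in(-\pi,0)$.
\end{enumerate}
\end{Lem}
\begin{proof}
The argument for (a) is standard. Each $\cO_x$ lies in $\cP_z(1)$. If $G\in\cP_z(>0)$, then $\Hom(G,\cO_x[j])=0$ for $j<0$, so $G\in\D^{\leq0}$. If $G\in\cP_z(\leq1)$, then Serre duality gives $\Hom(G,\cO_x[j])=0$ for $j>N$, so $G\in\D^{\geq-N}$. The second inclusion follows by taking orthogonals.

For (b), we have $Z_z(\cO(s))=-(s-z)^N/N!$. So the formula holds up to an even integer, which is independent of $z$ by continuity. The nonzero maps $\cO(s)\to\cO_x$ and $\cO_x\to\cO(s)[N]$ show that the phase lies in $[1-N,1]$. The stated expression takes all values in $(1-N,1)$ as $z$ varies, so the even integer is zero.
\end{proof}

\begin{Lem}\label{lem:lip}
There is a constant $C_0$ such that the following hold for all $G\in\Db(\bP)$.
\begin{enumerate}[(a)]
\item If $z,w\in\HH$ have hyperbolic distance $\rho$, then $\cP_z(\theta)\subset\cP_w([\theta-C_0\rho,\theta+C_0\rho])$, and
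\[
m_w(G)\leq e^{C_0\rho}m_z(G),\qquad|Z_w(G)-Z_z(G)|\leq(e^{C_0\rho}-1)\,m_z(G).
\]
\item The mass $m_{b+ia}(G)$ is non-decreasing in $a$.
\item If $a\geq1$, then $\sum_jh^j(\bP,G)\leq C_0\,m_{ia}(G)$.
\end{enumerate}
\end{Lem}
\begin{proof}
It suffices to prove (a) and (b) on $A$. Write $Z'_z=\partial_zZ_z$. We claim that every $\tau_z$-stable $S$ satisfies
\begin{equation}\label{eq:der}
a\,|Z_z'(S)|\leq C_0|Z_z(S)|,\qquad\Ima\bigl(Z_z'(S)/Z_z(S)\bigr)\leq0 .
\end{equation}
The functors $F^*$, $F_*$ and $\otimes h^*\cO(\pm1)$ preserve semistability and the quantity $aZ'_z(S)/Z_z(S)$, while sending $z$ to $pz$, $z/p$ and $z\pm1$. So for the first inequality we may assume that $S$ is semistable and that $z$ lies in the compact set $\{|b|\leq1,\ 1\leq a\leq p\}$. There the inequality follows from the support property, whose constant is locally uniform.

Apply the Bayer property at $qz$ to $F^{e*}S$. By Lemma \ref{lem:exact}, the phases of $S$ at $z+1/q$ are at most its phase at $z$. A stable object remains stable nearby \cite{BM11,BMS16}, so letting $q\to\infty$ gives the second inequality.

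Now filter $G$ by $\tau_z$-stable objects $S_j$, refining its HN filtration. For $w$ near $z$, we have $m_w(G)\leq\sum_j|Z_w(S_j)|$, with equality at $w=z$. Also, the phases of $G$ at $w$ lie between the smallest and the largest phase of the $S_j$ at $w$. By \eqref{eq:der}, along any path of unit hyperbolic speed, the upper right derivatives of the continuous functions $\log m(G)$, $\phi^+(G)$ and $-\phi^-(G)$ are at most $C_0$. This gives the first two claims of (a). The third follows by integrating $|Z'_w(G)|\leq C_0m_w(G)/\Ima w$.

The second inequality in \eqref{eq:der} says that $\partial_a|Z_z(S_j)|\geq0$. So along a downward vertical path the upper right derivative of $m(G)$ is at most $0$. This proves (b).

By Lemma \ref{lem:amp}(a), a semistable object has cohomology in at most $2N+1$ degrees. Hence (c) follows from (b) and Theorem \ref{thm:input}(5), after enlarging $C_0$.
\end{proof}

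By Corollary \ref{cor:functor} applied to the identity functor, for small $\rho$ we obtain
\begin{equation}\label{eq:lip}
\|\nu_w(G)-\nu_z(G)\|\leq C\rho\,m_z(G).
\end{equation}

\begin{Lem}\label{lem:bundle}
Let $V$ be a vector bundle on a closed subscheme $\kappa\colon Y\hookrightarrow\bP$. There is $C$ such that, for all $z$ and all $G\in\Db(Y)$ with $\kappa_*G\in\cP_z(\phi)$,
\[
\kappa_*(G\otimes V)\in\cP_z([\phi-C/a,\phi+C/a]).
\]
If $Y=\bP$ and $a\geq1$, then also $|Z_z(G\otimes V)-\operatorname{rk}(V)Z_z(G)|\leq(C/a)|Z_z(G)|$.
\end{Lem}
\begin{proof}
We may assume that $\phi\in(0,1]$, so that $G\in\D^{[-N,0]}$. Choose an exact sequence $0\to V'\to V_N\to\dots\to V_0\to V\to0$ in which each $V_j$ is a sum of line bundles $\cO_Y(s)$. Then $V'$ is locally free. By Lemma \ref{lem:lip}(a), the phases of $\kappa_*(G\otimes V_j)[j]$ are at least $\phi-C/a$. By Lemma \ref{lem:amp}(a), those of $\kappa_*(G\otimes V')[N+1]$ exceed $1$. This gives the lower bound.

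For the upper bound, dualize such a resolution of $V^\vee$. Its last term $V''$ contributes $\kappa_*(G\otimes V'')[-N-1]\in\D^{\geq1}\subset\cP_z(\leq0)$, and the other terms have phases at most $\phi+C/a$.

On $\bP$, write $[V]=\sum_sc_s[\cO(-s)]$. Then $Z_z(G\otimes V)=\sum_sc_sZ_{z+s}(G)$ and $\sum_sc_s=\operatorname{rk}V$, so Lemma \ref{lem:lip}(a) applies.
\end{proof}

\begin{Prop}\label{prop:push}
There is $C$ such that, for $a$ sufficiently large and all $G\in\Db(\bP)$,
\[
F_*\cP_{pz}(\phi)\subset\cP_z([\phi-C/a,\phi+C/a]),\qquad
\|\nu_z(F_*G)-\nu_{pz}(G)\|\leq(C/a)\,m_{pz}(G).
\]
\end{Prop}
\begin{proof}
Filter the structure sheaf of $\bP\times_{F,\bP,F}\bP$ by the powers of the ideal of the diagonal. The quotients are the truncated symmetric powers $V_j$ of $\Omega_\bP$, which are vector bundles of total rank $p^N$. By flat base change, $F^*F_*S$ has a filtration with factors $S\otimes V_j$.

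Let $S\in\cP_{pz}(\phi)$. By Lemma \ref{lem:bundle}, the $\sigma_{pz}$-phases of $F^*F_*S$ are within $C/a$ of $\phi$, and its central charge is $p^NZ_{pz}(S)(1+O(1/a))$. By Lemma \ref{lem:exact}, the $\sigma_z$-phases of $F_*S$ are the same, and $Z_z(F_*S)=Z_{pz}(S)(1+O(1/a))$. We conclude by Corollary \ref{cor:functor}.
\end{proof}

\section{Stability on the perfection}\label{sec:limit}

\subsection{The limit measure}
Fix $E\in\Perf(X)$ and $z\in\HH$. For a coherent sheaf $\cM$ on $X$, put
\[
E_q(\cM)=\iota_*(F^{e*}E\otimes\cM),\qquad E_q=E_q(\cO_X).
\]
The Tor-amplitude of $F^{e*}E$ is bounded independently of $e$. By Lemma \ref{lem:amp}(a), all HN measures of these objects are supported in one compact interval.

\begin{Prop}\label{prop:limit}
We have $m_{qz}(E_q(\cM))=O(q^{\dim\cM})$. The measures $q^{-n}\nu_{qz}(E_q)$ converge as $q\to\infty$.
\end{Prop}
\begin{proof}
We argue by induction on $d=\dim\cM$. Every $\cM$ has a finite filtration with factors $\cO_Y(s)$, where $Y\subset X$ is integral. By Lemmas \ref{lem:basic} and \ref{lem:lip}(a), we may assume that $\cM=\cO_Y$. Put $\nu^{(q)}=\nu_{qz}(E_q(\cO_Y))$, and let $x_q$ be its mass.

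The sheaf $F_*\cO_Y$ has generic rank $p^d$. So there is an injection $\cO_Y(-s)^{\oplus p^d}\to F_*\cO_Y$ whose cokernel has dimension less than $d$. The projection formula gives $F_*E_{pq}(\cO_Y)=E_q(F_*\cO_Y)$. For large $q$ we therefore have
\begin{align*}
\|\nu^{(pq)}-\nu_{qz}(E_q(F_*\cO_Y))\|&\leq Cx_{pq}/q&&\text{by Proposition \ref{prop:push},}\\
\|\nu_{qz}(E_q(F_*\cO_Y))-p^d\nu_{qz}(E_q(\cO_Y(-s)))\|&\leq Cq^{d-1}&&\text{by Lemma \ref{lem:basic} and induction,}\\
\|\nu_{qz}(E_q(\cO_Y(-s)))-\nu^{(q)}\|&\leq Cx_q/q&&\text{by \eqref{eq:lip}.}
\end{align*}
Comparing masses gives $x_{pq}\leq p^d(1+C/q)x_q+Cq^{d-1}$. Since $\sum_ep^{-e}$ converges, $q^{-d}x_q$ is bounded. Substituting this bound into the three estimates, we find
\[
\|(pq)^{-d}\nu^{(pq)}-q^{-d}\nu^{(q)}\|=O(1/q).
\]
So the sequence is Cauchy. The case $Y=X$ is the second claim.
\end{proof}

\begin{Def}
We set $\hn_z(E)=\lim_{q\to\infty}q^{-n}\nu_{qz}(\iota_*F^{e*}E)$.
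\end{Def}

By construction $\hn_{pz}(F^*E)=p^n\hn_z(E)$. Hence $\hn_z$ extends to $\cD$ by the same rule as $\hZ_z$. Every morphism and every triangle of $\cD$ comes from some copy of $\Perf(X)$, and the conditions of Definition \ref{def:pm} pass to the limit. So $\hn_z$ is a phase measure.

To find its central charge, we use Riemann--Roch \cite[Chapter 18]{Ful98}. It gives
\[
Z_{qz}(E_q)=-\int_Xe^{-qzH}\ch(F^{e*}E)\cap\bigl([X]+\gamma\bigr),
\]
where $\gamma$ is a fixed class with components of dimension less than $n$. Since $\ch_j(F^{e*}E)=q^j\ch_j(E)$, we obtain $q^{-n}Z_{qz}(E_q)\to\hZ_z(E)$.

\subsection{Almost semistable objects}

\begin{Lem}\label{lem:smooth}
Assume that $X$ is smooth. There is $C$ such that, for $a$ sufficiently large, every $G\in\Db(X)$ with $\iota_*G\in\cP_z(\phi)$ satisfies $\supp\hn_z(G)\subset[\phi-C/a,\phi+C/a]$.
\end{Lem}
\begin{proof}
Put $G'=\iota_*F^*G$. Then $F_*G'=\iota_*(G\otimes F_*\cO_X)$, and $F_*\cO_X$ is a vector bundle. Choose $\epsilon=C/a<\frac12$ so that the phase bounds of Proposition \ref{prop:push}, and of Lemma \ref{lem:bundle} for this bundle, both hold with $\epsilon$. In particular, the $\sigma_z$-phases of $F_*G'$ are within $\epsilon$ of $\phi$.

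Let $S$ be the first $\sigma_{pz}$-HN factor of $G'$, let $\psi$ be its phase, and put $Q=\Cone(S\to G')$. Suppose that $\psi>\phi+2\epsilon$. In the triangle
\[
F_*Q[-1]\to F_*S\to F_*G',
\]
the outer terms have phases less than $\psi-\epsilon$. The middle term is nonzero and has phases at least $\psi-\epsilon$. This is a contradiction. The same argument applies to the last HN factor, so the $\sigma_{pz}$-phases of $G'$ are within $2C/a$ of $\phi$.

By Theorem \ref{thm:input}(4), the HN filtration of $G'$ comes from $\Db(X)$. We may thus repeat the argument for its factors, with $pz$ in place of $z$. The errors add up to at most $\sum_e2C/(p^ea)\leq4C/a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
All the statements are compatible with the scaling rule, so we may assume that the objects and morphisms lie in the zeroth copy of $\Perf(X)$. The hyperbolic distance is invariant under $z\mapsto qz$. Hence \eqref{eq:lip}, the mass bound in Lemma \ref{lem:lip}(a), and Lemma \ref{lem:lip}(b) pass to the limit. This proves (d).

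\smallskip
(a) On the disc $|w-z|\leq a/2$ we have $|\hZ_w(E)|\leq\hm_w(E)\leq C\hm_z(E)$. The function $\hZ_w(E)$ is a polynomial in $w$ of degree at most $n$. So its $j$-th derivative at $w=b$, which is $\pm H^j\ch^{bH}_{n-j}(E)$, is bounded by $Ca^{-j}\hm_z(E)$.

Now let $E\neq0$, and let $x$ be a closed point of its support. Let $K$ be the Koszul complex of $n$ linear forms that vanish at $x$ and have finitely many common zeros on $X$. The object $E\otimes K$ is built from twists and shifts of $E$, so $\hm_z(E\otimes K)\leq C\hm_z(E)$.

The mass of a complex with finite support is the total length of its cohomology sheaves. The top cohomology of the stalk $(E\otimes K)_x$ surjects onto $k(x)$. Hence that of $F^{e*}(E\otimes K)_x$ surjects onto $\cO_{X,x}/\mathfrak m_x^{[q]}$, and so onto $\cO_{X,x}/\mathfrak m_x^q$. The length of this module is at least a positive multiple of $q^n$. Thus $\hm_z(E\otimes K)>0$, and $\hm_z(E)>0$.

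\smallskip
(b) We work with $\sigma_{qz}$. By weak convergence, $(E_q)_{\leq\theta}$ and $(E'_q)_{>\theta}$ have mass $o(q^n)$. Fix $\eta\in\R$, and let $I_\eta$ be the image of $\mathcal H_\eta(E_q)\to\mathcal H_\eta(E'_q)$. Then $(I_\eta)_{>\theta}$ is a subobject of $(\mathcal H_\eta E'_q)_{>\theta}$, and $(I_\eta)_{\leq\theta}$ is a quotient of $(\mathcal H_\eta E_q)_{\leq\theta}$. In the notation of the proof of Lemma \ref{lem:basic}, this gives $\lambda_\eta(I_\eta)=o(q^n)$. By the long exact sequence,
\[
\ell_{(\Cone f)_q}(\eta)=\ell_{E'_q}(\eta)+\ell_{E_q[1]}(\eta)-\lambda_\eta(I_\eta)-\lambda_{\eta-1}(I_{\eta-1}).
\]
Divide by $q^n$ and pass to the limit. Since $\ell$ determines the measure, (b) follows.

\smallskip
(c) Take $q$ large. Let $B_j$ be the HN factors of $F^{e*}E$ with respect to $\iota^\sharp\sigma_{qz}$, with phases $\phi_j$. Viewed in the $e$-th copy of $\Perf(X)=\Db(X)$, they form a filtration of $E$ in $\cD$. By Lemma \ref{lem:smooth}, $\hn_z(B_j)$ is supported within $\epsilon'=C/(qa)$ of $\phi_j$.

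Put $c_j=|\hZ_z(B_j)|$. Then $|\hZ_z(B_j)-c_je^{i\pi\phi_j}|\leq\pi\epsilon'c_j$, and Lemma \ref{lem:filt} gives
\[
\Bigl\|\hn_z(E)-\sum_jc_j\delta_{\phi_j}\Bigr\|\leq5\pi\epsilon'\sum_jc_j .
\]
For small $\epsilon'$, this inequality forces $\sum_jc_j\leq2\hm_z(E)$. So its right side tends to zero as $q\to\infty$.\qed

\section{The zero volume limit}\label{sec:boundary}

\subsection{From phases to cohomology}
In the next proposition, $O(\cdot)$ and $o(\cdot)$ refer to a sequence whose index we suppress. We write $\cP,Z,\nu,m$ for the data of $\sigma_{ia}$.

\begin{Prop}\label{prop:fatou}
Let $D\subset\bP$ be a hyperplane. Consider a sequence of triples $(G,a,M)$, where $a\to\infty$, $M>0$, and the objects $G\in\Db(\bP)$ have cohomology sheaves in a fixed range of degrees. Assume that
\[
m(G)=O(M),\qquad a\cdot m(G\otimes\cO_D)=o(M),\qquad h^j(\bP,G)/M\to h^j\ \text{ for all }j.
\]
Then $\nu(G)/M$ converges weakly to $\sum_jh^j\delta_{1-j}$.
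\end{Prop}

\begin{proof}
By compactness we may assume that $\nu(G)/M$ converges to some measure $\nu_\infty$. Put $c=1/(4C_0)$ and $d=\lfloor ca\rfloor$. By Lemma \ref{lem:lip}(a), twisting by $\cO(-d)$ moves phases by at most $\frac14$. Define
\[
K(G')=G'\otimes\cO_{dD}=\Cone(G'(-d)\to G').
\]
We call a sequence $G'$ \emph{thin} if $m(K(G'))=o(M)$. The sheaf $\cO_{dD}$ has a filtration with factors $\cO_D(-j)$ for $0\leq j<d$. So $m(K(G))\leq Cd\cdot m(G\otimes\cO_D)$, and $G$ is thin.

\smallskip
\noindent\textbf{Claim 1.} If $\nu_\infty(\{\theta\})=0$, then $G^+=G_{>\theta}$ and $G^-=G_{\leq\theta}$ are thin.

\smallskip
Write $K^\pm=K(G^\pm)$. Since $G^+(-d)[1]\in\cP(>\theta+\frac34)$, we have $K^+\in\cP(>\theta)$. The Bayer property gives $G^-(-d)\in\cP(\leq\theta)$, so $K^-[-1]\in\cP(\leq\theta)$. From the triangle $K^-[-1]\to K^+\to K(G)$ we deduce that
\[
\ell_{K^+}(x)\leq\ell_{K(G)}(x)\qquad\text{for all }x\geq\theta .
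\]
Fix $0<\eta<\frac14$. Integrating over $x\geq\theta$ gives
\[
(1-\cos\pi\eta)\cdot\nu(K^+)\bigl((\theta+\eta,\infty)\bigr)\leq2\,m(K(G))=o(M).
\]

Next take $x=\theta+2\eta-1$. The object $G^+(-d)[1]$ has no phases in $(x,x+1]$, so $\ell_{K^+}(x)\leq\ell_{G^+}(x)$. The weight $\sin\pi(\phi-x)$ is at least $\sin\pi\eta$ on $(\theta,\theta+\eta]$, and at most $2\sin\pi\eta$ on $(\theta,\theta+2\eta]$. Hence
\[
\nu(K^+)\bigl((\theta,\theta+\eta]\bigr)\leq2\,\nu(G)\bigl((\theta,\theta+2\eta]\bigr).
\]
Together the two bounds give $\limsup m(K^+)/M\leq2\nu_\infty([\theta,\theta+2\eta])$. Letting $\eta\to0$ shows that $G^+$ is thin. Then $G^-$ is thin by Lemma \ref{lem:basic}.

\smallskip
\noindent\textbf{Claim 2.} If $G'$ is thin, then for every fixed $r\in\Z$,
\[
\sum_j|h^j(G'(rd))-h^j(G')|=o(M),\qquad\chi(G')+Z(G')=o(M).
\]

The cone of $G'((r-1)d)\to G'(rd)$ is $K(G')(rd)$. By Lemma \ref{lem:lip}(a) and (c), its total cohomology has dimension $o(M)$. The first estimate follows by induction on $|r|$.

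For the second, consider the polynomial $Q(u)=Z_{au}(G')$, of degree at most $N$. We have $Q(u)-Q(u+d/a)=Z_{au}(K(G'))$. By Lemma \ref{lem:lip}(a) this is $o(M)$ uniformly on the disc $|u-i|\leq\frac12$, so all its coefficients are $o(M)$. Since $d/a\to c>0$, all non-constant coefficients of $Q$ are $o(M)$. Thus $Z(G')=Q(i)=Q(0)+o(M)$. By Riemann--Roch, $\chi(G')+Q(0)$ is a fixed linear combination of the numbers $a^{-j}Q^{(j)}(0)$ with $j\geq1$. This proves Claim 2.

\smallskip
Now let $l\in\Z$, and let $\theta\in(-l,1-l)$ satisfy $\nu_\infty(\{\theta\})=0$. By Lemma \ref{lem:amp}(b), we can fix $r$ so large that eventually
\[
\phi(\cO(rd))>\theta+l,\qquad\phi(\cO(-rd-N-1))+N<\theta+l+1 .
\]
Indeed, the two left sides are close to $1$ when $r$ is large. It follows that
\begin{align*}
H^j(G^-(-rd))&=\Hom(\cO(rd),G^-[j])=0&&\text{for }j\leq l,\\
H^j(G^+(rd))^\vee&=\Hom(G^+,\cO(-rd-N-1)[N-j])=0&&\text{for }j>l.
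\end{align*}
By the two claims, $h^j(G^-)=o(M)$ for $j\leq l$, and $\sum_{j>l}h^j(G^+)=o(M)$. The long exact sequence then gives $h^j(G^+)=h^j(G)+o(M)$ for $j\leq l$. Using Claim 2 once more, we obtain
\begin{equation}\label{eq:vertex}
\int_{(\theta,\infty)}e^{i\pi\phi}\,d\nu_\infty=\lim\frac{Z(G^+)}M=-\lim\frac{\chi(G^+)}M=-\sum_{j\leq l}(-1)^jh^j .
\end{equation}

The right side does not depend on $\theta\in(-l,1-l)$. So the integral of $e^{i\pi\phi}$ between two such values of $\theta$ is zero. As they differ by less than $1$, the measure $\nu_\infty$ vanishes between them. Hence $\nu_\infty$ is supported on $\Z$. Subtracting \eqref{eq:vertex} for $l-1$ from \eqref{eq:vertex} for $l$ gives $\nu_\infty(\{1-l\})=h^l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Put $G_q=E_q(\lfloor tq\rfloor)$, and choose a hyperplane $D$ that does not contain $X$. By \eqref{eq:lip}, for each fixed $a>0$ we have
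\[
q^{-n}\nu_{iqa}(G_q)\longrightarrow\hn_{-t+ia}(E).
\]
Note that $G_q\otimes\cO_D=E_q(\cO_{X\cap D})(\lfloor tq\rfloor)$. By Lemma \ref{lem:lip} and Proposition \ref{prop:limit} at the point $-t+i$, there is a constant $C$ such that for all $q$ and all $a\leq1$,
\[
m_{iqa}(G_q)\leq Cq^n,\qquad m_{iqa}(G_q\otimes\cO_D)\leq Cq^{n-1},\qquad\sum_jh^j(G_q)\leq Cq^n .
\]

Take any subsequence of the $q$ along which every $q^{-n}h^j(G_q)$ has a limit $h^j$, and any sequence $a_s\to0$. Choose $q_s$ in the subsequence so large that $q_sa_s\geq s$ and
\[
\|q_s^{-n}\nu_{iq_sa_s}(G_{q_s})-\hn_{-t+ia_s}(E)\|\leq1/s .
\]
The triples $(G_{q_s},q_sa_s,q_s^n)$ satisfy the assumptions of Proposition \ref{prop:fatou}, because $q_sa_s\cdot Cq_s^{n-1}=o(q_s^n)$. Therefore $\hn_{-t+ia_s}(E)\to\sum_jh^j\delta_{1-j}$. The left side does not involve the chosen subsequence. So the limits $\hh^j(E,t)$ exist and are equal to $h^j$.
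\end{proof}

\begin{Cor}
For every $a>0$ we have $\sum_j\hh^j(E,t)\leq\hm_{-t+ia}(E)$. If $\hn_z(E)$ is a single nonzero atom for every $z\in\HH$, then the polynomial $\hZ_z(E)$ has only real roots, and for each $t$ at most one $\hh^j(E,t)$ is nonzero.
\end{Cor}
\begin{proof}
The inequality follows from Theorems \ref{thm:main}(d) and \ref{thm:boundary}. Under the second assumption, $|\hZ_z(E)|=\hm_z(E)>0$ on $\HH$, and the polynomial has real coefficients. A weak limit of single atoms has at most one atom.
\end{proof}

\subsection{From cohomology to Hilbert--Kunz multiplicities}

\begin{proof}[Proof of Corollary \ref{cor:HK}]
Let $f_1,\dots,f_r$ be the given generators. Then $F^{e*}V$ is the kernel of
\[
(f_1^q,\dots,f_r^q)\colon\bigoplus_l\cO_X(-qd_l)\to\cO_X .
\]
The inclusion $R\subset\bigoplus_sH^0(X,\cO(s))$ has finite colength. Hence, uniformly in $q$ and $s$,
\[
\dim(R/I^{[q]})_s=h^0(\cO_X(s))-\sum_lh^0(\cO_X(s-qd_l))+h^0(F^{e*}V(s))+O(1).
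\]
There is $T$ such that the left side vanishes for $s\geq Tq$, and for smaller $s$ it is $O(q^n)$. By definition,
\[
e_{\mathrm{HK}}(I)=\lim_{q\to\infty}q^{-n-1}\dim R/I^{[q]}=\lim_{q\to\infty}\int_0^\infty q^{-n}\dim(R/I^{[q]})_{\lfloor tq\rfloor}\,dt .
\]
The integrand converges pointwise to $\frac{H^n}{n!}\bigl(t^n-\sum_l(t-d_l)_+^n\bigr)+\hh^0(V,t)$. By Theorem \ref{thm:boundary}, $\hh^0(V,t)$ is the limit of $\hn_{-t+ia}(V)([\frac12,\frac32])$ as $a\to0$. Dominated convergence completes the proof.
\end{proof}

\end{document}
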